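\documentclass[12pt,twoside]{amsart}
\usepackage{geometry,amsmath,amssymb,mathrsfs,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\numberwithin{equation}{section}

\title[Splitting of separatrices for torus maps]{Splitting of separatrices and chaotic phenomena for torus maps preserving no linear foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
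Resonances of torus maps close to rotations are expected to produce chaos, but the effect lies beyond all orders of perturbation theory.

We study diffeomorphisms $x\mapsto x+\Omega+\eps f(x)$ of the two-torus, where $f$ is an arbitrary trigonometric polynomial. We prove that either the map preserves a foliation by parallel lines, or every saddle connection has an iterate which is a straight segment. No smallness or non-degeneracy is assumed. This is a counterpart of Ushiki's theorem for maps that are not invertible in the complex domain.

We deduce that, if two Fourier coefficients of $f$ avoid an algebraic hypersurface, then for every small $\eps\ne0$ there are strange attractors for a non-null set of frequencies $\Omega$.

For the usual models of three coupled oscillators, in which $f$ has only first harmonics, we obtain a complete alternative. Either a linear foliation is preserved and the entropy always vanishes, or horseshoes appear at every sufficiently weak nonzero coupling.
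\end{abstract}

\keywords{Foliation preserving torus map, Resonance, Splitting of separatrices, Strange attractor, Bogdanov--Takens point, Wiman--Valiron theory.}
\subjclass[2020]{37C29, 37E30, 37G25, 30D35}
\maketitle

\section{Introduction}

Ruelle and Takens \cite{RT71} proposed that quasi-periodic motion with several frequencies can turn into a strange attractor under an arbitrarily weak perturbation. Three frequencies are enough \cite{NRT78}.

The perturbations in these papers are designed for the purpose. In applications the form of the coupling is given, and one can only tune its strength and the frequencies. For three oscillators, the return map is then modeled by a family
\begin{equation}\label{family}
F_{\Omega,\eps}(x)=x+\Omega+\eps f(x),\qquad x\in\TT^2=\RR^2/2\pi\ZZ^2,
\end{equation}
with $f$ a fixed trigonometric polynomial. Such families have been explored numerically in \cite{Kan84,GOY85,KO85,SM24}. The bifurcation theory of \cite{KMG89,BGKM91} predicts chaos near their resonances, however small $\eps$ is.

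For a given $f$ this prediction is hard to confirm. Near a resonance the map agrees to all orders in $\eps$ with a flow, and flows on surfaces have zero entropy. Everything depends on an exponentially small splitting of separatrices \cite{FS90,FS96}. The splitting is known to occur for generic analytic families \cite{FS96,BRS96}, but this says nothing about a finite dimensional class of models. The asymptotic formulas for it contain a constant which has to be computed numerically in each example \cite{Gel03,GN08}.

Moreover, the prediction fails for the maps that preserve a linear foliation. He and de la Llave \cite{HdlL22} showed that the resonances of such maps generate invariant objects quite different from those of general torus maps.

Our goal is to prove a converse. For trigonometric polynomials, an invariant linear foliation is the \emph{only} obstruction to the splitting of separatrices, apart from those carried by periodic straight lines (Theorem \ref{splitting}). We then obtain strange attractors at every weak coupling for all $f$ outside an algebraic hypersurface (Theorem \ref{generic}). For couplings with first harmonics only, we show that the foliation preserving families are exactly the families without chaos (Theorem \ref{first}). To our knowledge, chaos at every weak coupling had not been proved for the models quoted above.

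The proof makes no attempt to compute the splitting. It uses instead the growth of the invariant manifolds in the complex domain.

\subsection{Foliation preserving mappings}

Throughout the paper
\[
f(x)=\sum_{k\in\Sigma}a_ke^{ik\cdot x},\qquad a_{-k}=\overline{a_k}\in\CC^2\setminus\{0\},
\]
where $\Sigma\subset\ZZ^2\setminus\{0\}$ is finite and the product $k\cdot x$ is bilinear. We use the same letter for $F=F_{\Omega,\eps}$, its lift to $\RR^2$ and its extension to $\CC^2$. We call $\eps$ \emph{admissible} if $\eps\neq0$ and $F$ is a diffeomorphism of $\TT^2$. This does not depend on $\Omega$, and holds for all small $\eps\ne0$.

\begin{definition}
We say that $f$ is \emph{foliation preserving} if there is $\ell\in\RR^2\setminus\{0\}$ such that $\ell\cdot f(x)$ is a function of $\ell\cdot x$. Equivalently, $\ell\cdot a_k=0$ for all $k\in\Sigma$ not parallel to $\ell$.
\end{definition}

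This means that $F$ permutes the lines $\ell\cdot x=\mathrm{const}$. If they have rational slope, $F$ is a skew product. If they have irrational slope, then $\ell\cdot f=0$ and we get, up to a translation, the maps of \cite{HdlL22}.

Note that if $f$ is not foliation preserving, then $\Sigma$ spans $\RR^2$ and $\ell\cdot f\not\equiv0$ for every $\ell\ne0$.

\begin{proposition}\label{zero}
If $f$ is foliation preserving, then $F_{\Omega,\eps}$ has zero topological entropy for all $\Omega$ and all admissible $\eps$.
\end{proposition}

\noindent\textbf{Proof.}
In the rational case, $F$ factors onto a circle homeomorphism and acts by homeomorphisms between the circle fibers, so Bowen's inequality \cite{Bow71} applies. In the irrational case, $\ell\cdot F(x)-\ell\cdot x$ is constant, so every ergodic measure has a zero Lyapunov exponent. Ruelle's inequality \cite{Rue78} for $F$ and $F^{-1}$ gives the result.
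\qed

\subsection{Resonances and connections}

Near a resonant frequency $2\pi p/q$, with $p\in\ZZ^2$ and $q\geq1$, one studies the fixed points of the planar map
\begin{equation}\label{G}
G_\Omega=F_{\Omega,\eps}^{\,q}-2\pi p .
\end{equation}

\begin{definition}
A \emph{connection} of $F$ is a real analytic immersion $c:[0,1]\to\RR^2$ such that, for some $p$ and $q$, we have $G_\Omega\circ c=c\circ u$. Here $u$ is an analytic diffeomorphism of $[0,1]$ that fixes the endpoints and satisfies $u'(0)>1\geq u'(1)$.
\end{definition}

The main example is an unstable branch of a periodic saddle which is also a stable branch of a periodic saddle.

Ushiki \cite{Ush80} proved that an entire map of $\CC^2$ \emph{with an entire inverse} has no saddle connections: the two invariant manifolds would glue into a compact curve in $\CC^2$. The maps \eqref{family} are in general infinite-to-one on $\CC^2$. The stable manifold is then not parametrized by an entire function, and the argument breaks down. The conclusion can also fail, see Remark \ref{sharp}.

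\subsection{Preliminaries}

For an entire function or map $u$, we write $M(r,u)$ for its maximum modulus and $T(r,u)$ for its Nevanlinna characteristic. We use the supremum norm in $\CC^s$. A property holds \emph{for most} $r=e^t$ if it holds for all large $t$ outside a set of finite Lebesgue measure. The constants $c,C>0$ may change from line to line.

The three parts of the next lemma can be found in \cite{Hay64}, \cite{Hay74} and \cite{Val49}, respectively.

\begin{lemma}\label{classical}
Let $g$ be a non-constant entire function.
\begin{enumerate}[(a)]
\item We have $\log M(r,g)\le 3T(er,g)$, $T(r,g)=o(T(r,e^{ig}))$ and
\[
T(r,e^{ig})=\frac1{4\pi}\int_0^{2\pi}|\im g(re^{i\theta})|\,d\theta+O(1).
\]
For most $r$, $T(r,g')=O(T(r,g))$ and $\log M(r,g)\le T(r,g)^{1.1}$.
\item \emph{(Wiman--Valiron)} Let $B(t)=\log M(e^t,g)$, let $\nu(t)$ be the central index of $g$ at radius $e^t$, and put $\delta=\nu^{-2/3}$. Then $\nu$ is non-decreasing, tends to the degree of $g$ (possibly infinite), and $\int_0^t\nu\le B(t)+C$. For most $t$ we have $\nu(t)\le B(t)^{1.1}$, $\nu(t+12\delta(t))\le2\nu(t)$ and
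\[
g(s_te^{\omega})=(1+o(1))\,g(s_t)e^{\nu\omega}\qquad\text{for }|\omega|\le300\,\delta,
\]
where $s_t$ is a point of maximum modulus on $|s|=e^t$.
\item If $g$ is transcendental and solves a linear differential equation with polynomial coefficients, then $\log M(r,g)\ge r^c$ for large $r$.
\end{enumerate}
\end{lemma}

We also need a theorem of Steinmetz \cite{Ste80}, in the form of \cite{GO89}, and two facts of differential algebra. Lemma \ref{algebra}(a) is the Kolchin--Ostrowski theorem \cite{Kol68}. Short proofs of the other two statements are recalled in the Appendix.

\begin{lemma}\label{steinmetz}
Let $g$, $\Psi_0,\dots,\Psi_m$, $h_0,\dots,h_m$ be entire, with $g$ non-constant, $\Psi_0\not\equiv0$ and some $h_l\not\equiv0$. Assume that $\sum h_l\,\Psi_l(g)=0$ and that $\sum T(r,h_l)=O(T(r,g))$ along a sequence $r\to\infty$. Then $\sum Q_l\Psi_l=0$ for some polynomials $Q_l$, not all zero.
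\end{lemma}

\begin{lemma}\label{algebra}
Let $(K,D)$ be a differential field containing $\CC$.
\begin{enumerate}[(a)]
\item Assume that $Dz_j/z_j\in K$ for $j=1,2$ and that $K(z_1,z_2)$ has constants $\CC$. If $z_1,z_2$ are algebraically dependent over $K$, then $z_1^{k_1}z_2^{k_2}\in K$ for some $k\in\ZZ^2\setminus\{0\}$.
\item Assume that $z$ is transcendental over $K$, that $Dz/z\in K$ and that $K(z)$ has constants $\CC$. Let $v$ and $E\ne0$ be algebraic over $K(z)$, with $DE=iE\,Dv$. Then $v$ is algebraic over $K$, and $E=hz^\rho$ with $\rho\in\QQ$ and $h$ algebraic over $K$.
\end{enumerate}
\end{lemma}

Finally, we recall the results on homoclinic orbits that we will use.

\begin{lemma}\label{homoclinic}
Let $G_\gamma$ be a real analytic one-parameter family of diffeomorphisms of a compact surface, with a saddle fixed point of eigenvalues $0<\lambda_s<1<\lambda_u$.
\begin{enumerate}[(a)]
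\item \emph{\cite{BW95,Kat80}} If $W^u$ and $W^s$ cross topologically at a homoclinic point, then $G_\gamma$ has positive entropy, and hence a horseshoe.
\item \emph{\cite{Tak92}} Assume that $\log\lambda_u/\log\lambda_s$ is not constant. Consider compact arcs of $W^u$ and $W^s$ which move continuously, the endpoints of each staying off the other. If they are disjoint for one parameter and cross for another, then for some parameter there is a quadratic homoclinic tangency which unfolds generically.
\item \emph{\cite{PT93,MV93}} A parameter with such a tangency is a limit of other such parameters. Assume that at this parameter $\lambda_s\lambda_u<1$ and the eigenvalues avoid a certain finite list of resonances. Then $G_\gamma$ has a H\'enon-like strange attractor for a set of $\gamma$ of positive measure, and infinitely many sinks for some $\gamma$.
\end{enumerate}
\end{lemma}

See \cite{Duj23} for a discussion of (b) and for its complex version.

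\subsection{Organization of this paper}

In Section \ref{sec chaos} we state the splitting theorem and derive its consequences. We show that every Bogdanov--Takens point generates horseshoes (Theorem \ref{BT}). We locate such points by resonant normal forms (Theorem \ref{generic}), and we work out completely the example of first harmonics (Theorem \ref{first}).

Section \ref{sec value} contains the proof of the splitting theorem. It does not use the other results of Section \ref{sec chaos}.

\section{Resonances and chaotic phenomena}\label{sec chaos}

The averaged flow at a resonance often has a homoclinic loop, which breaks to one side or the other as $\Omega$ varies. For the map, the two separatrices must also exchange sides. If they can never coincide, they have to cross. In this section we make this argument precise.

\subsection{Splitting of separatrices}

Our main result is the following.

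\begin{theorem}\label{splitting}
Let $f$ be a trigonometric polynomial which is not foliation preserving. Let $\eps$ be admissible and $\Omega\in\RR^2$. Then every connection $c$ of $F=F_{\Omega,\eps}$ has an iterate $F^j\circ c$ which lies on a straight line.

In particular, no connection is a closed loop in $\RR^2$.
\end{theorem}

The last assertion holds because an immersed arc on a line has distinct endpoints. We postpone the proof of the theorem to Section \ref{sec value}.

\begin{remark}\label{sharp}
Both exceptions occur. Let $u(t)=t+\eps\sin t$ with $0<\eps<1$. The foliation preserving map $(u(x_1),u(x_2))$ leaves the graph of $u$ invariant, and this graph contains a curved connection.

The map $(x_1+\pi+\eps\sin x_2,\ x_2+\eps\sin x_1)$ preserves no linear foliation. It exchanges the line $x_2=0$ with a sine curve, and both contain connections.
\end{remark}

\begin{remark}
The regularity of the invariant circles generated by resonances is discussed in \cite{HdlL22}. Under the hypotheses of Theorem \ref{splitting}, an invariant circle with a periodic orbit of tangential multiplier larger than one is never analytic, unless it is straight.
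\end{remark}

\subsection{Horseshoes and attractors generated by resonance}

Fix an admissible $\eps$. Suppose that the map \eqref{G} has a fixed point $x_*$ for $\Omega=\Omega_*$, and that $\partial_\Omega G$ is invertible there. The nearby fixed points form a graph $\Omega=\Phi(x)$. We put
\[
A(x)=DG_{\Phi(x)}(x)-I,\qquad \Delta=\det A,\qquad \tau=\operatorname{tr}A .
\]

\begin{definition}\label{defBT}
We call $x_*$ a \emph{Bogdanov--Takens (BT) point} if
\begin{enumerate}[(i)]
\item $A(x_*)$ is nilpotent and nonzero;
\item $\partial_K\Delta(x_*)\ne0$, where $K$ spans $\ker A(x_*)$;
\item $\tau$ changes sign at $x_*$ along the curve $\{\Delta=0\}$.
\end{enumerate}
It is \emph{regular} if the zero in (iii) is simple, and \emph{dissipative} if $\partial_K(\tau+\Delta)\,\partial_K\Delta>0$ at $x_*$.

BT points and regular BT points of a vector field $V$ are defined in the same way, with $A=DV$.
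\end{definition}

\begin{theorem}\label{BT}
Let $f$ be a trigonometric polynomial and let $\eps$ be admissible.
\begin{enumerate}[(a)]
\item If there is a BT point, then $F_{\Omega,\eps}$ has a horseshoe for a non-empty open set of $\Omega$.
\item If there is a regular dissipative BT point, then $F_{\Omega,\eps}$ has a H\'enon-like strange attractor for a set of $\Omega$ which is not Lebesgue null. It also has infinitely many sinks for some $\Omega$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Proof.}
Scale $K$ so that $\partial_K\Delta(x_*)=2$, and choose $L$ with $A(x_*)L=K$. Since $A=-\partial_\Omega G\,D\Phi$, we have $D\Phi(x_*)K=0$. Hence $\partial_KA(x_*)=D^2G[K,\cdot]$, and the normalization reads
\begin{equation}\label{quadratic}
\tfrac12D^2G_{\Omega_*}(x_*)[K,K]\in -L+\RR K .
\end{equation}
It follows that $f$ is not foliation preserving. Indeed, the leaves would be parallel to the only eigenvector $K$, and then $D^2G[K,K]$ would be parallel to $K$. So Theorem \ref{splitting} applies.

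We use the standard rescaling near a BT point (compare \cite{BRS96}). Fix a small $\gamma_0>0$. By (ii) and (iii), for small $\eta>0$ the curve $\{\Delta=-\eta^2\}$ contains an arc $I_\eta$ on which $\gamma=\tau/\eta$ stays in $[-\gamma_0,\gamma_0]$ and equals $\pm\gamma_0$ at the two ends. These arcs can be chosen to shrink to $x_*$ as $\eta\to0$.

For $P\in I_\eta$ let $K_P=A(P)L-\tau(P)L$. Then $K_P\to K$, and $A(P)K_P=\eta^2L$ by the Cayley--Hamilton theorem. In the coordinates $x=P+\eta^2XK_P+\eta^3YL$, formula \eqref{quadratic} gives
\[
G_{\Phi(P)}(X,Y)=(X,Y)+\eta\,\big[(Y,\ X-X^2+\gamma Y)+o(1)\big].
\]
The error tends to zero with all its derivatives on compact sets. Hence the iterate of order $\lfloor1/\eta\rfloor$ approaches the time-one map of
\begin{equation}\label{flow}
\dot X=Y,\qquad \dot Y=X-X^2+\gamma Y .
\end{equation}
By the stable manifold theorem, compact arcs of $W^{u}(P)$ and $W^s(P)$ approach those of \eqref{flow} in the $C^1$ sense.

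For $\gamma=0$, the flow has a homoclinic loop through $(3/2,0)$. Near this point, for the flow and for the map, we write the two separatrices as graphs $X=X^u(Y)$ and $X=X^s(Y)$ over $|Y|\le1/10$. Let $d=X^u-X^s$. The energy $E=Y^2/2-X^2/2+X^3/3$ satisfies $\dot E=\gamma Y^2$, and $\partial_XE>0$ near $(3/2,0)$. So for the flow, $d$ is $\gamma$ times a positive smooth function.

For the map with $\eta$ small, we therefore have $d>0$ at one end of $I_\eta$ and $d<0$ at the other. The sets of $P\in I_\eta$ for which $d\ge0$ everywhere, or $d\le0$ everywhere, are closed and non-empty. They are disjoint, because $d\equiv0$ would give a connection which is a closed loop. So $d$ changes sign for some $P$. This persists for all $\Omega$ near $\Phi(P)$, and Lemma \ref{homoclinic}(a) proves (a).

\smallskip
In the regular case $(\eta,\gamma)$ are analytic coordinates for $P$, and locally for $\Omega$. The convergence above includes derivatives in $\gamma$, so $\partial_\gamma d>0$. The equation $d=0$ is thus equivalent to $\gamma=\chi(Y)$, where $\chi$ is analytic and tends to zero with $\eta$. By Theorem \ref{splitting}, $\chi$ is not constant.

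A homoclinic orbit moves along the two graphs in steps of size $O(\eta)$. Hence $\chi$ takes all its values on $|Y|\le C\eta$, and has a strict local minimum at some $Y_0$ there. Small arcs over $Y_0$ are disjoint for $\gamma<\chi(Y_0)$ and cross for $\gamma$ slightly larger, while their endpoints stay apart.

We check that $P$ is dissipative for $\gamma=\chi(Y_0)$. Let $\mathcal D$ be the region bounded by the two separatrices from $P$ to the point over $Y_0$. The areas of $\mathcal D$ and of its image differ by the integral of $d$ over an interval of length $O(\eta)$. On this interval $d=o(\eta)$, since $d(Y_0)=0$ and $\partial_Yd=o(1)$. Thus
\[
o(\eta^2)=\int_{\mathcal D}(\det DG-1)=\int_{\mathcal D}\big(\det DG(P)-1+b\eta^2X+o(\eta^2)\big)\,dX\,dY,
\]
where $b=\partial_K(\tau+\Delta)(x_*)>0$. As $\int_{\mathcal D}X$ has a positive limit, $\det DG(P)<1$.

The product of the eigenvalues of $P$ is $1+\eta\gamma-\eta^2$, which equals one for exactly one $\gamma$. So the analytic function $\log\lambda_u/\log\lambda_s$ of $\gamma$ is not constant. By Lemma \ref{homoclinic}(b),(c), there are infinitely many generic tangencies with $\gamma$ near $\chi(Y_0)$, and one of them avoids the finite list of resonances. Such a tangency persists for an interval of values of $\eta$. Lemma \ref{homoclinic}(c) and Fubini's theorem give (b).
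\qed

\begin{remark}\label{main resonance}
For $q=1$ we have $A=\eps Df$. Hence a BT point of the vector field $f$ produces horseshoes for \emph{every} admissible $\eps$.
\end{remark}

\subsection{Resonant normal forms with two harmonics}

Let $\Omega_0=2\pi p/q$. We call $k$ \emph{resonant} if $k\cdot\Omega_0\in2\pi\ZZ$. As in \cite{HdlL22}, we remove the non-resonant harmonics order by order. Suppose that the first resonant harmonics $k\ne0$ appear at order $\eps^m$. Then we obtain $h=O(\eps)$, a constant $c(\eps)$ and a resonant trigonometric polynomial $V$ with
\begin{equation}\label{cohomology}
h(\theta+\Omega_0)-h(\theta)=\eps f(\theta+h(\theta))+c(\eps)-\eps^mV(\theta)+O(\eps^{m+1}).
\end{equation}
In the variables $x=\theta+h(\theta)$ and $\Omega=\Omega_0+c(\eps)+\eps^m\mu$ we have
\[
G_\Omega(\theta)=\theta+q\eps^m\big(\mu+V(\theta)+O(\eps)\big),\qquad A=q\eps^m\big(DV+O(\eps)\big).
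\]
Condition (ii) of Definition \ref{defBT} is open, and a change of sign of $\tau$ persists under perturbation. We have therefore proved the following.

\begin{lemma}\label{averaging}
If $V$ has a BT point, then so does $G$ for all small $\eps\neq0$. If the former is regular, so is the latter. If $\eps^m\,\partial_K\operatorname{tr}DV\;\partial_K\det DV>0$, the latter is dissipative.
\end{lemma}

We call $v\in\CC^2$ \emph{elliptic} if $\re v$ and $\im v$ are linearly independent.

\begin{lemma}\label{two}
Let $V(x)=\re(v_1e^{ik\cdot x}+v_2e^{ik'\cdot x})$ with $k,k'$ independent.
\begin{enumerate}[(a)]
\item If $v_1$ is elliptic and $k\cdot v_2\ne0$, then $V$ has a BT point.
\item If $(v_1,v_2)\in\RR^8$ is outside the zero set of a nonzero polynomial, then $V$ has two regular BT points at which $\partial_K\tau\,\partial_K\Delta$ takes opposite signs.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof.}
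In the linear coordinates $\theta=(k\cdot x,k'\cdot x)$ we have $V=\alpha(\theta_1)+\beta(\theta_2)$, with $\alpha''=-\alpha$ and $\beta''=-\beta$. Thus $\Delta=\det(\alpha',\beta')$ and $\tau=\alpha_1'+\beta_2'$.

(a) Suppose first that $v_2$ is not elliptic. After a translation, $\beta=b\sin\theta_2$ with $b\in\RR^2$ and $b_1\ne0$. Take $\theta_2=\pi/2$ and a zero $\theta_1$ of $\alpha'_1$, which is simple. There $DV$ is nilpotent and nonzero, $K=(0,1)$ and $\partial_K\Delta=\alpha_2'b_1\neq0$. Along $\theta_2=\pi/2$ we have $\Delta=0$ and $\tau=\alpha_1'$. So this is a BT point.

Suppose now that $v_2$ is elliptic. For a unit vector $n$, let $\theta(n)$ be the point where $n\cdot V$ is maximal. This defines a regular closed curve. On it $\alpha'$ and $\beta'$ are nonzero and orthogonal to $n$, so $DV$ has rank one. The derivative $\partial_K\Delta$ is then a nonzero multiple of
\[
n\cdot D^2V[K,K]=-K_1^2\,n\cdot\alpha-K_2^2\,n\cdot\beta<0 .
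\]
On this curve $\tau$ is analytic and odd in $n$, and equals $\beta_2'\neq0$ for $n=(1,0)$. Hence it changes sign somewhere, which gives a BT point.

(b) For fixed $\theta$, the vectors $\alpha',\beta',\alpha'',\beta''$ are linear coordinates on $\RR^8$. The nonzero nilpotent matrices $(\alpha',\beta')$ form a set of dimension two. For each of them, both
\[
\partial_K\tau=K_1\alpha_1''+K_2\beta_2''\quad\text{and}\quad
\det(\nabla\tau,\nabla\Delta)=\alpha_1''\det(\alpha',\beta'')-\beta_2''\det(\alpha'',\beta')
\]
are nonzero polynomials in $(\alpha'',\beta'')$. For the second one, note that it contains the terms $-\alpha_2'\alpha_1''\beta_1''$ and $\beta_1'\alpha_2''\beta_2''$, and that $(\alpha_2',\beta_1')\ne0$.

So the pairs $(v_1,v_2)$ for which one of these vanishes at some nonzero nilpotent point form a semialgebraic set of dimension at most $2+2+3=7$. Outside this set, if $v_1,v_2$ are elliptic, the BT point of (a) is regular and has $\partial_K\tau\ne0$. The translation by $(\pi,\pi)$ changes $V$ into $-V$ and provides the second point.
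\qed

\begin{theorem}\label{generic}
For each $n\geq1$ there is a nonzero real polynomial $\Pi_n$ on $\CC^2\times\CC^2=\RR^8$ with the following property. Let $f$ have degree at most $n$ in each variable, and assume $\Pi_n(a_{(n,1)},a_{(-1,n)})\ne0$.

Then there is $\eps_0>0$ such that, for every $0<|\eps|<\eps_0$, the map $F_{\Omega,\eps}$ has a horseshoe for a non-empty open set of $\Omega$, a H\'enon-like strange attractor for a non-null set of $\Omega$, and infinitely many sinks for some $\Omega$.
\end{theorem}

\noindent\textbf{Proof.}
Take $q=n^2+1$ and $p=(n,1)$. The resonant vectors form a lattice of index $q$, generated by the orthogonal vectors $(n,1)$ and $(-1,n)$. Apart from these two and their opposites, its nonzero elements have Euclidean length at least $\sqrt{2q}>\sqrt2\,n$. So \eqref{cohomology} holds with $m=1$ and a field $V$ with exactly these two harmonics. Apply Lemma \ref{two}(b), Lemma \ref{averaging} and Theorem \ref{BT}.
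\qed

Note that no condition is imposed on the other Fourier coefficients.

\subsection{Example: couplings with first harmonics}

Consider
\begin{equation}\label{model}
f(x)=\re\big(v_1e^{ix_1}+v_2e^{ix_2}\big),\qquad v_1,v_2\in\CC^2 .
\end{equation}
This is the family of \cite{SM24}. It contains the coupled circle maps of \cite{Kan84} and the Kim--Ostlund coupling $f=-(\sin x_2,\sin x_1)$ studied in \cite{KO85,BGKM91}. It is foliation preserving exactly when $f_1$ does not depend on $x_2$, or $f_2$ does not depend on $x_1$, or $f$ takes values in a line.

\begin{theorem}\label{first}
For $f$ as in \eqref{model}, exactly one of the following holds.
\begin{enumerate}[(i)]
\item $f$ is foliation preserving, and $F_{\Omega,\eps}$ has zero entropy for all $\Omega$ and all admissible $\eps$.
\item For every sufficiently small $\eps\ne0$, $F_{\Omega,\eps}$ has a horseshoe for a non-empty open set of $\Omega$.
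\end{enumerate}
In case (ii), if $v_1$ or $v_2$ is elliptic, the conclusion holds for every admissible $\eps$. For $(v_1,v_2)$ outside an algebraic hypersurface, the conclusions of Theorem \ref{BT}(b) hold for every admissible $\eps$.
\end{theorem}

\noindent\textbf{Proof.}
By Proposition \ref{zero} we may assume that $f$ is not foliation preserving. If $v_1$ or $v_2$ is elliptic, use Lemma \ref{two}(a) and Remark \ref{main resonance}. The last assertion follows from Lemma \ref{two}(b): for $A=\eps Df$, one of the two points has $\partial_K\tau\,\partial_K\Delta>0$, and it is dissipative.

If neither vector is elliptic, a translation gives $f=2b_1\cos x_1+2b_2\cos x_2$. Here $b_1,b_2\in\RR^2$ are independent, and $e_1\cdot b_2$, $e_2\cdot b_1$ are nonzero. We use a resonance of period five,
\[
\Omega_0=\tfrac{2\pi}5(2,\sigma),\qquad \sigma=\pm1 .
\]
The terms of order $\eps^m$ in \eqref{cohomology} only contain harmonics with $|k_1|+|k_2|\le m$. Up to order three, the nonzero resonant ones are $\pm(j+2l)$ with
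\[
(j,l)=(-e_1,\sigma e_2)\qquad\text{or}\qquad(j,l)=(\sigma e_2,e_1).
\]
So \eqref{cohomology} holds with $m=3$ and two harmonics. By Lemmas \ref{averaging} and \ref{two}(a), it suffices to choose $\sigma$ so that both coefficients are elliptic.

Write $b_{\pm e_s}=b_s$ and $D_k=(e^{ik\cdot\Omega_0}-1)^{-1}$. The leading Fourier coefficients of $h$ are
\begin{gather*}
h_j=D_jb_j,\qquad h_l=D_lb_l,\qquad h_{2l}=iD_{2l}(l\cdot h_l)b_l,\\
h_{j+l}=iD_{j+l}\big[(j\cdot h_l)b_j+(l\cdot h_j)b_l\big].
\end{gather*}
The coefficient of $e^{i(j+2l)\cdot\theta}$ in $V$ is
\[
\big[i\,j\cdot h_{2l}-\tfrac12(j\cdot h_l)^2\big]b_j+\big[i\,l\cdot h_{j+l}-(l\cdot h_j)(l\cdot h_l)\big]b_l .
\]
Put $\lambda=e^{il\cdot\Omega_0}$, so that $e^{ij\cdot\Omega_0}=\lambda^{-2}$. Put also $\beta=j\cdot b_l\neq0$, $\beta'=l\cdot b_j\neq0$ and $r=(l\cdot b_l)/\beta$. The coefficient becomes
\[
-\frac{\beta\,(\beta z_1b_j+\beta'z_2b_l)}{(\lambda-1)^2(\lambda+1)},\qquad
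z_1=r+\frac{\lambda+1}2,\quad z_2=r(\lambda^3-\lambda^2)-\lambda^2-\lambda .
\]
It is elliptic if and only if $\im(z_2\bar z_1)\ne0$. Using $\lambda^5=1$ and writing $c=\re\lambda$, we find
\[
\im(z_2\bar z_1)=-\im\lambda\;\big[\,4c\,r^2+\tfrac32(1+2c)\,r+1+c\,\big].
\]
For the first harmonic $c=\cos\frac{2\pi}5$. The discriminant of the bracket is $(11-7\sqrt5)/8<0$, so the bracket never vanishes. For the second harmonic $c=\cos\frac{4\pi}5$, and changing $\sigma$ changes $r$ into $-r$. Since $1+2c$ and $1+c$ are nonzero, the bracket cannot vanish at both $r$ and $-r$.
\qed

\begin{remark}
We expect the alternative (i)--(ii) to hold for all trigonometric polynomials, but we have not proved this. Theorem \ref{splitting} has no exceptional cases. What is missing is a resonance with a homoclinic loop for the degenerate couplings left out of Theorem \ref{generic}. Our method also gives no lower bound for the size of the chaotic regions.
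\end{remark}

\section{Value distribution theory for the separatrices}\label{sec value}

In this section we prove Theorem \ref{splitting}. We write $f$ instead of $\eps f$. We assume that $f$ is not foliation preserving and that $c$ is a connection with no iterate on a line, and we look for a contradiction.

In Subsection \ref{curves} we extend the connection to an entire curve on which $F$ is not injective. In Subsections \ref{growth} and \ref{rescaling} we find pairs of very large discs $x\ne\tilde x$ on this curve with
\[
x+\sum a_ke^{ik\cdot x}=\tilde x+\sum a_ke^{ik\cdot\tilde x}.
\]
In Subsection \ref{conclusion} we show that the exponentials must cancel among themselves, which leaves $x=\tilde x$.

The use of Wiman--Valiron theory and of Steinmetz's theorem for composite functions comes from factorization theory, see in particular \cite{Ber90}. The rescaling is in the spirit of Zalcman's lemma \cite{Zal75}, and the passage to subharmonic limits follows an idea of \cite{ES92}.

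\subsection{The entire curves of a connection}\label{curves}

Consider the set of all germs of irreducible complex analytic curves in $\CC^2$. With the local normalizations as charts, it is a Hausdorff complex manifold of dimension one, and it projects holomorphically to $\CC^2$. Every non-constant holomorphic map from a Riemann surface to $\CC^2$ has a unique lift to it.

Let $S_j$ be the component containing the lift of $F^j\circ c$. The map $F$ induces non-constant holomorphic maps $S_j\to S_{j+1}$, and the translation by $2\pi p$ identifies $S_j$ with $S_{j+q}$. The return map of $S_0$ has two fixed points, with multipliers $u'(0)>1$ and $u'(1)\le1$.

By the Schwarz lemma $S_0$ is not hyperbolic, and hence no $S_j$ is. No $S_j$ is compact, so each is the plane $\CC$ or the cylinder $\CC/2\pi i\ZZ$. Passing to universal covers, we obtain entire maps $\Gamma_j:\CC\to\CC^2$ and non-constant entire functions $g_j$ with
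\[
F\circ\Gamma_j=\Gamma_{j+1}\circ g_j,\qquad \Gamma_{j+q}=\Gamma_j+2\pi p .
\]
No $\Gamma_j$ lies on a line. Since the two multipliers differ, some $g_j$ is not affine.

For an entire curve $x=(x_1,x_2)$ not on a line, let $\cF(x)$ be the field generated over $\CC$ by $x_1$, $x_2$ and all $d^mx_2/dx_1^m$. It is a differential field for $D=d/dx_1$. This construction commutes with reparametrizations of the curve.

\begin{lemma}\label{independence}
No $\Gamma_j$ is a polynomial map, and one of the following holds.
\begin{enumerate}[(I)]
\item For every $x=\Gamma_j$, the functions $e^{ix_1},e^{ix_2}$ are algebraically independent over $\cF(x)$.
\item There are independent $k,k'\in\ZZ^2$ such that all frequencies of $k\cdot f$ lie in $\ZZ k'$ and all frequencies of $k'\cdot f$ lie in $\ZZ k$.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof.}
Let $\Lambda_j=\{k\in\ZZ^2: e^{ik\cdot\Gamma_j}\in\cF(\Gamma_j)\}$. Elements of $\cF(\Gamma_j)$ have characteristic $O(T(r,\Gamma_j))$ for most $r$. So $\Lambda_j$ has rank at most one, by Lemma \ref{classical}(a).

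Write $x=\Gamma_j$ and $y=F\circ x$. Let $m,m'$ be a basis of $\ZZ^2$ with $\Lambda_j\subset\ZZ m$. By Lemma \ref{algebra}(a), $z=e^{im'\cdot x}$ is transcendental over $K=\cF(x)(e^{im\cdot x})$. Moreover $\cF(y)\subset K(z)$.

Suppose that $0\ne k\in\Lambda_{j+1}$. Then $k\cdot y$ and $e^{ik\cdot y}$ both belong to $K(z)$, so $k\cdot y$ is algebraic over $K$ by Lemma \ref{algebra}(b). But it is a Laurent polynomial in $z$. Hence all frequencies of $k\cdot f$ lie in $\ZZ m$. If $\Lambda_j$ were trivial, $m$ could be any primitive vector and we would get $k\cdot f=0$, which is excluded. By periodicity, the groups $\Lambda_j$ are therefore all trivial or all non-trivial.

If they are trivial, (I) holds. Suppose that $\Gamma_{j+1}$ is polynomial, so that it lies on an algebraic curve $Q=0$. By (I), $Q(x(s)+\Omega+f(\xi))=0$ for all $s\in\CC$ and $\xi\in\CC^2$. So every column of $Df(\xi)$ is parallel to every $x'(s)$. As $x$ is not on a line, $f=0$, a contradiction.

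If they are non-trivial, no $\Gamma_j$ is polynomial, since $e^{ik\cdot\Gamma_j}$ is not a rational function. Let $k_j$ be primitive with $\Lambda_j\subset\ZZ k_j$. We have shown that the nonzero function $k_{j+1}\cdot f$ has its frequencies in $\ZZ k_j$. Since $f$ is not foliation preserving, $k_j$ and $k_{j+1}$ are independent. Thus $k_3=\alpha k_1+\beta k_2$ with $\alpha\neq0$, and $k_3\cdot f$ has a frequency in $\ZZ k_0$. So $k_2=\pm k_0$, and (II) holds for $k_0,k_1$.
\qed

We now fix one index $j$. If the surfaces are all planes or all cylinders, we choose it so that $g_j$ is not affine. Otherwise we choose it so that $S_j$ is a plane and $S_{j+1}$ is a cylinder. We write
\[
x=\Gamma_j,\qquad H=\Gamma_{j+1},\qquad g=g_j,\qquad y=F\circ x=H\circ g .
\]
Let $\cP$ be the ring of entire functions generated over $\CC$ by $x_1,x_2$ and their derivatives with respect to the variable $s$.

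\subsection{Comparison of growth}\label{growth}

Let $B,\nu,\delta,s_t$ be as in Lemma \ref{classical}(b). Put $U(t)=\log M(e^t,x)$. This function is convex, and its right derivative $N(t)$ tends to infinity because $x$ is transcendental.

Since $1/\nu\le\delta$, Rouch\'e's theorem allows us to remove the error in Lemma \ref{classical}(b) by a change of variable. For most $t$ we get a holomorphic function $\sigma$ on $|\omega|\le200\delta$ with
\begin{equation}\label{sigma}
g(\sigma(\omega))=g(s_t)e^{\nu\omega},\qquad \sigma(\omega)=s_te^{\omega+o(1/\nu)},\qquad \sigma'=(1+o(1))\,\sigma .
\end{equation}
Let $\lambda\in[-1,0]$. When $\omega=(\lambda+i\theta)/\nu$ and $|\theta|\le\pi$, the point $g(\sigma(\omega))$ describes the whole circle of radius $e^{B+\lambda}$. As $\log|F(x)|\le C(1+|x|)$, one of these $\omega$ satisfies
\begin{equation}\label{large}
\log M(e^{B+\lambda},H)\le C\big(1+|x(\sigma(\omega))|\big).
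\end{equation}

We also need a lower bound for $y$. The functions $e^{ik\cdot x}$, $k\in\ZZ^2$, are linearly independent over $\CC$ by Borel's theorem on exponential sums, because no $k\cdot x$ with $k\ne0$ is constant. Fix $k\in\Sigma$ and a component $a_{k,\iota}\neq0$. In the Wronskian of the exponentials indexed by $\Sigma$, replace $e^{ik\cdot x}$ by $f_\iota(x)=y_\iota-x_\iota-\Omega_\iota$. This multiplies it by $a_{k,\iota}$. Dividing by the other exponentials, we get
\[
p\,e^{ik\cdot x}=\sum_lp_l\,(y_\iota-x_\iota-\Omega_\iota)^{(l)},\qquad p,p_l\in\cP,\quad p\ne0 .
\]
So $T(r,e^{ik\cdot x})=O(T(r,y)+T(r,x))$ for most $r$. Since $\Sigma$ spans $\RR^2$, Lemma \ref{classical}(a) gives $\int|\im x(re^{i\theta})|\,d\theta\le C\log M(r,y)$. By the Schwarz integral formula, for most $t$,
\begin{equation}\label{lower}
c\,\delta\,e^{U(t-\delta)}\le \log M(e^t,y)\le\log M(e^{B},H).
\end{equation}

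The next lemma says that $x$ varies a lot on the discs \eqref{sigma}.

\begin{lemma}\label{fast}
The set of $t>0$ with $N(t-6\delta(t))\ge\nu(t)^{3/4}$ has infinite measure.
\end{lemma}

\noindent\textbf{Proof.}
This is clear if $g$ is a polynomial, so assume $\nu\to\infty$. We first show that $\mathcal E=\{t>0: N(t)\ge\nu(t)^{4/5}\}$ has infinite measure. Otherwise, since $N$ is non-decreasing, for most $t$ we have
\[
U(t)\le\int_0^t\nu^{4/5}+C\nu(t)^{4/5}.
\]
By Lemma \ref{classical} it follows that, for most $t$,
\begin{equation}\label{slow}
U(t)=o(B(t)),\qquad U(t)\le B(t-1)+C\nu(t)^{4/5}\le C\,T(e^t,g).
\end{equation}

Choose a transcendental component $H_\iota$ and let $m=|\Sigma|+1$. Every derivative of $y_\iota$ is a combination of the $m$ functions $1$ and $e^{ik\cdot x}$, $k\in\Sigma$, with coefficients in $\cP$. So $y_\iota,\dots,y_\iota^{(m)}$ are linearly dependent over $\cP$. By the chain rule this is a relation $\sum h_lH_\iota^{(l)}(g)=0$. The $h_l$ are polynomials in $x$ and the derivatives of $x$ and $g$, and they are not all zero.

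By \eqref{slow}, Lemma \ref{steinmetz} applies, and $H_\iota$ solves a linear differential equation with polynomial coefficients. Lemma \ref{classical}(c) and \eqref{large} with $\lambda=-1$ now give $cB(t)\le U(t)+C$. This contradicts \eqref{slow}.

Consider the intervals $[t,t+12\delta(t)]$, for large $t\in\mathcal E$ with $\nu(t+12\delta(t))\le2\nu(t)$. They cover a set of infinite measure. By Vitali's lemma, a disjoint subfamily has infinite total length. If $t'$ is in the right half of such an interval, then $N(t'-6\delta(t'))\ge N(t)\ge\nu(t')^{3/4}$.
\qed

\subsection{Rescaling}\label{rescaling}

\begin{lemma}\label{discs}
There are numbers $R_n\to\infty$ and holomorphic functions $s_n(\zeta),\tilde s_n(\zeta)$, defined on discs that exhaust $\CC$, such that $x_n=x\circ s_n$ and $\tilde x_n=x\circ\tilde s_n$ have the following properties.
\begin{enumerate}[(i)]
\item $F(x_n)\equiv F(\tilde x_n)$ and $x_n\not\equiv\tilde x_n$.
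\item $(x_n,\tilde x_n)/R_n$ converges locally uniformly to a non-constant entire map $(\xi,\tilde\xi):\CC\to\CC^4$.
\item $\log|s_n'|=o(R_n)$ locally uniformly. For every $p\in\cP\setminus\{0\}$ and $L\ge1$,
\[
R_n^{-1}\log\max_{|\zeta|\le L}|p\circ s_n|\longrightarrow0 .
\]
The same holds for $\tilde s_n$.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof.}
Take $t=t_n\to\infty$ in the set of Lemma \ref{fast} and outside the exceptional sets above. We omit the index $n$.

\emph{The two discs.} For $|w|\le1$ put $\omega=\delta(100w-10)$, $s=\sigma(\omega)$ and $\tilde s=\sigma(\tilde\omega)$, where $\tilde\omega$ is defined as follows.

If $S_{j+1}$ is a plane, let $\tilde\omega=\omega+2\pi i/\nu$. Then $g(\tilde s)=g(s)$. By the choice of $j$, the surface $S_j$ is a plane and $\nu\ge2$, so $\tilde s\ne s$.

If $S_{j+1}$ is a cylinder, let $\tilde\omega=\omega+\nu^{-1}\log(1+2\pi i/g(s))$. This is well defined, since $\log|g(s)|\ge B-110\nu^{1/3}\ge0.9B$. Then $g(\tilde s)=g(s)+2\pi i$, so $\tilde s\ne s$. If $S_j$ is also a cylinder, $g$ is not affine and $|\tilde s-s|\le Ce^{t-0.9B}\to0$.

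In all cases $y(s)=y(\tilde s)$, while $s$ and $\tilde s$ define different points of $S_j$. By the uniqueness of lifts, $x(s)\not\equiv x(\tilde s)$. This gives (i).

\emph{The choice of scale.} Let $Z(w)=(x(s),x(\tilde s))$ and $m(\varrho)=\log\max_{|w|\le\varrho}|Z|$. Put
\[
m_0=U(t-6\delta),\qquad \beta=\delta N(t-6\delta).
\]
Then $\beta\to\infty$ and $\beta\ge\delta^{-1/8}$. By \eqref{sigma}, $m(1/50)\le m_0$. By \eqref{large} with $\lambda=0$, \eqref{lower} and the convexity of $U$,
\[
m(1/2)\ge U(t-\delta)-\log(1/\delta)-C\ge m_0+4\beta .
\]
Let $\varrho\in[0,1)$ maximize $m(\varrho)-\beta/(1-\varrho)$. The maximum is at least $m_0+2\beta$, so $\varrho>1/50$. Put $R=e^{m(\varrho)}$ and $a=\beta/(1-\varrho)^2$. Since $\log R\ge m_0+\beta/(1-\varrho)$, we have
\begin{equation}\label{polylog}
t\le m_0\le\log R,\qquad a\le(\log R)^2,\qquad 1/\delta\le(\log R)^8 .
\end{equation}
Also $a(1-\varrho)\to\infty$. For each fixed real $L$, maximality gives
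\begin{equation}\label{normal}
m(\varrho+L/a)\le\log R+L+o(1).
\end{equation}

Choose $w_0$ with $|w_0|=\varrho$ and $|Z(w_0)|=R$, and set $w=w_0+\zeta/a$. By \eqref{normal}, a subsequence of $Z/R$ converges to an entire map. The limit has norm one at $\zeta=0$. By \eqref{normal} with $L=-1$, it has norm at most $1/e$ somewhere. This gives (ii).

\emph{The bounds in (iii).} The modulus of $ds/d\zeta$ is comparable to $\delta e^t/a$. So the first assertion follows from \eqref{polylog}. By Cauchy estimates, \eqref{polylog} and \eqref{normal}, we have $|p|\le R^C$ on $|s|\le e^{t-7\delta}$, and $|p(s(w))|\le R^C$ on $|w|\le\varrho+L/a$.

For the lower bound we use an elementary fact. Let $\psi\le0$ be subharmonic in a disc, with $\psi\ge-b$ at a point of the concentric disc of half the radius. Then the mean of $\psi$ is at least $-Cb$, by the submean inequality after a M\"obius transformation. Hence $\max\psi\ge-Cb/\rho^2$ on every subdisc of relative radius $\rho$.

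Apply this to $\log(|p|/R^C)$ on $|s|\le e^{t-7\delta}$, using a fixed point where $p\neq0$. The image of $|w|\le1/100$ contains a subdisc of relative radius $c\delta$. So $\log|p(s(w))|\ge-C\delta^{-2}\log R$ for some $|w|\le1/100$. Apply the fact again on $|w|\le\varrho+1/a$. We get
\[
\log\max_{|\zeta|\le1}|p\circ s|\ge-Ca^2\delta^{-2}\log R,
\]
and the right side is $o(R)$ by \eqref{polylog}. The same argument applies to $\tilde s$.
\qed

\subsection{Proof of Theorem \ref{splitting}}\label{conclusion}

\subsubsection{An asymptotic differential field}

Fix a non-principal ultrafilter on the indices $n$, and take all limits along it. Let $\mathscr O$ be the ring of sequences $h=(h_n)$ of holomorphic functions on the discs of Lemma \ref{discs} for which $R_n^{-1}\log|h_n|$ is locally uniformly bounded above.

By the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Hor83}, there are two possibilities. Either $R_n^{-1}\log|h_n|$ converges in $L^1_{\rm loc}$ to a subharmonic function $v(h)$ on $\CC$, or it tends to $v(h)=-\infty$ locally uniformly. In the second case we call $h$ \emph{negligible}. We have
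\[
v(hh')=v(h)+v(h'),\qquad v(h+h')\le\max(v(h),v(h')).
\]
So the negligible sequences form a prime ideal. It is stable under $d/d\zeta$ by Cauchy estimates. Let $\cK$ be the field of fractions of the quotient, with the induced derivation.

We claim that $h\mapsto(h\circ s_n)$ embeds the ring $\cP[e^{\pm ix_1},e^{\pm ix_2}]$ in $\cK$. A nonzero $h$ is a sum of linearly independent terms $h_l=p_le^{ik_l\cdot x}$, $1\le l\le m$. The Wronskians satisfy
\[
W(h,h_2,\dots,h_m)=W(h_1,\dots,h_m)=p\,e^{ik\cdot x},\qquad 0\ne p\in\cP .
\]
If $h\circ s_n$ were negligible, so would be all $h^{(l)}\circ s_n$, and hence $p\circ s_n$. This contradicts Lemma \ref{discs}(iii) and proves the claim. The same holds for $\tilde s_n$.

From now on $x,\tilde x,e^{ik\cdot x},e^{ik\cdot\tilde x}$ denote the classes in $\cK$ of the corresponding sequences. We write $\cF$ for the image of $\cF(x)$ under the first embedding, and $D=d/dx_1$.

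\subsubsection{Cancellation of the exponentials}

For an entire function $\gamma$, let $f_\gamma$ be the sum of the terms of $f$ with $k\cdot(\xi-\xi(0))=\gamma$. Define $\tilde f_\gamma$ in the same way from $\tilde\xi$. We claim that, in $\cK^2$,
\begin{equation}\label{classes}
f_\gamma(x)=\tilde f_\gamma(\tilde x)\quad(\gamma\ne0),\qquad\quad x+f_0(x)=\tilde x+\tilde f_0(\tilde x).
\end{equation}

Fix a component, and let $h_\gamma\in\mathscr O$ be the difference of the two sides. By Lemma \ref{discs}(i), $\sum h_\gamma=0$. By Lemma \ref{discs}(ii), $v(h_\gamma)+\im\gamma$ is bounded above on $\CC$. By Liouville's theorem for subharmonic functions, it is a constant or $-\infty$. The finite $v(h_\gamma)$ are thus distinct harmonic functions. If there were any, one of them would exceed all the others on some open set, contradicting $\sum h_\gamma=0$. This proves \eqref{classes}.

Note also that a component of $f_\gamma(x)$ or $\tilde f_\gamma(\tilde x)$, or a linear combination of its components, vanishes in $\cK$ only if its coefficients do. This follows from the embeddings and the linear independence of the exponentials.

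\begin{lemma}\label{equal}
We have $x=\tilde x$ in $\cK^2$.
\end{lemma}

\noindent\textbf{Proof.}
Suppose first that Lemma \ref{independence}(II) holds. By symmetry we may assume that $k'\cdot\xi$ is not constant. Then $k\cdot f_0=0$, and $k\cdot f_\gamma\ne0$ for some $\gamma\ne0$. By \eqref{classes}, $k\cdot\tilde f_\gamma\ne0$. So $k'\cdot\tilde\xi$ is not constant, and $k\cdot\tilde f_0=0$. The last equation of \eqref{classes} gives $k\cdot x=k\cdot\tilde x$. Hence $k'\cdot f(x)=k'\cdot f(\tilde x)$, and $F(x)=F(\tilde x)$ gives $k'\cdot x=k'\cdot\tilde x$.

Suppose now that (I) holds. If $f_0=\tilde f_0=0$ we are done, so by symmetry assume $f_0\neq0$. By \eqref{classes}, the same nonzero $\gamma$ occur for $\xi$ and for $\tilde\xi$. Since $\Sigma$ spans $\RR^2$, the homomorphisms $k\mapsto k\cdot(\xi-\xi(0))$ and $k\mapsto k\cdot(\tilde\xi-\tilde\xi(0))$ on $\ZZ^2$ have the same rank. It is not zero by Lemma \ref{discs}(ii), and it is not two because $f_0\ne0$.

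Let $\ZZ k_0$ and $\ZZ\tilde k_0$ be their kernels, and put $z=e^{ik_0\cdot x}$, $\tilde z=e^{i\tilde k_0\cdot\tilde x}$. By (I), $z$ is transcendental over $\cF$. The equations \eqref{classes} take the form
\begin{align}
e^{i\kappa\cdot x}P(z)&=e^{i\tilde\kappa\cdot\tilde x}\tilde P(\tilde z),\label{nonzero class}\\
x+\varphi(z)&=\tilde x+\tilde\varphi(\tilde z).\label{zero class}
\end{align}
There is one equation \eqref{nonzero class} for each $\gamma\ne0$ that occurs, with $\kappa\in\Sigma\setminus\ZZ k_0$ and $\tilde\kappa\in\Sigma\setminus\ZZ\tilde k_0$. Here $P,\tilde P,\varphi,\tilde\varphi$ are Laurent polynomials with coefficients in $\CC^2$. The first three are nonzero, and the last two have no constant term.

\smallskip
\emph{Case 1: $\tilde z$ is algebraic over $\cF(z)$.} Then so are $\tilde x$ and $e^{i(\tilde\kappa\cdot\tilde x-\kappa\cdot x)}$. By Lemma \ref{algebra}(b), both $\tilde k_0\cdot\tilde x$ and $\tilde\kappa\cdot\tilde x-\kappa\cdot x$ are algebraic over $\cF$. Hence so is $\tilde x$. The same lemma gives $\tilde z=hz^\rho$, with $\rho\in\QQ$ and $h$ algebraic over $\cF$. Thus
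\[
\tilde x-x=\varphi(z)-\tilde\varphi(hz^\rho)
\]
does not depend on $z$. As $\varphi\ne0$, we must have $\rho\neq0$. The right side then has no constant term, so $\tilde x=x$.

\smallskip
\emph{Case 2: $\tilde z$ is transcendental over $\cF(z)$.} We show that this is impossible. Take any $\tilde\kappa\in\Sigma\setminus\ZZ\tilde k_0$, let $\gamma$ be its class, and choose a component with $a_{\tilde\kappa,\iota}\neq0$. Multiply the $\iota$-th components of the equations for $\gamma$ and $-\gamma$. Since $f$ is real, we get
\[
P_\iota(z)\,P_\iota^*(z)=\tilde P_\iota(\tilde z)\,\tilde P_\iota^*(\tilde z),
\]
where $(\sum c_mz^m)^*=\sum\bar c_mz^{-m}$. Both sides must be constant, so $P_\iota$ and $\tilde P_\iota$ are monomials. Hence $e^{i\tilde\kappa\cdot\tilde x}$ is a complex multiple of some $e^{i\kappa\cdot x}$, and
\begin{equation}\label{inF}
\tilde\kappa\cdot D\tilde x\in\cF .
\end{equation}

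Let $\tilde u=\tilde k_0\cdot\tilde x$ and $\psi(\tilde z)=i\tilde z\tilde\varphi'(\tilde z)$. We have $D\tilde u\neq0$, by the second embedding. Differentiating \eqref{zero class}, we see that $D\tilde x+\psi(\tilde z)D\tilde u\in\cF(z)^2$. Multiply by $\tilde k_0$ and by $\tilde\kappa$, use \eqref{inF}, and take the quotient. This gives
\[
\frac{\tilde\kappa\cdot\psi(\tilde z)}{1+\tilde k_0\cdot\psi(\tilde z)}\in\cF(z).
\]
This rational function of $\tilde z$ must be constant. Since $\psi$ has no constant term, it is zero. So $\tilde\kappa\cdot\tilde\varphi=0$ for every $\tilde\kappa\in\Sigma\setminus\ZZ\tilde k_0$.

If all these vectors are parallel, then all frequencies of $\tilde\kappa\cdot f$ are parallel to $\tilde\kappa$. This means that $f$ is foliation preserving, which is excluded. Otherwise $\tilde\varphi=0$, and $D\tilde x\in\cF^2$ by \eqref{inF}. Then \eqref{zero class} gives $z\varphi'(z)\,(k_0\cdot Dx)\in\cF^2$. This is impossible, because $\varphi\ne0$, $k_0\cdot Dx\ne0$ and $z$ is transcendental over $\cF$.
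\qed

\subsubsection{End of the proof}

By Lemma \ref{discs}(i), we have the exact identity
\[
J_n\,(\tilde x_n-x_n)=0,\qquad J_n=\int_0^1DF\big(x_n+\theta(\tilde x_n-x_n)\big)\,d\theta .
\]
By Lemma \ref{equal}, $\tilde x_n-x_n$ is negligible. So $\det J_n$ and $\det DF(x_n)$ define the same element of $\cK$.

The entire function $\det DF\circ\Gamma_j$ is not identically zero, because $\Gamma_j$ passes through real points and $F$ is a diffeomorphism of $\RR^2$. By the first embedding, its image in $\cK$ is nonzero. Hence $\det J_n\not\equiv0$ for some $n$, and for this $n$ we get $x_n\equiv\tilde x_n$.

This contradicts Lemma \ref{discs}(i) and proves Theorem \ref{splitting}.
\qed

\appendix

\section{Two auxiliary lemmas}

The results below are known, see \cite{Ste80,GO89} and \cite{Ros76}. We include proofs of the exact forms used above.

\subsection{Proof of Lemma \ref{steinmetz}}

After subtracting a constant from $g$ and translating the $\Psi_l$, we may assume $\Psi_0(0)\ne0$. Fix a large $n$. Counting unknowns, we find polynomials $P_0,\dots,P_m$ of degree at most $mn$, not all zero, with
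\[
P_l\Psi_0-P_0\Psi_l=O(w^{mn+n})\quad\text{at }w=0,\qquad 1\le l\le m .
\]
These conditions force $P_0\not\equiv0$. Put $E=\sum h_lP_l(g)$. By hypothesis, $\Psi_0(g)E=\sum h_l\,(P_l\Psi_0-P_0\Psi_l)(g)$. We use this formula where $|g|$ is small, and the definition of $E$ elsewhere. We see that $E/g^{mn+n}$ is entire and
\[
|E/g^{mn+n}|\,\max(1,|g|)^n\le C_n\sum|h_l| .
\]
If $E\not\equiv0$, averaging the logarithm over $|s|=r$ gives $nT(r,g)\le\sum T(r,h_l)+O(1)$. So $E\equiv0$ for large $n$.

The vectors $P\in\CC(w)^{m+1}$ with $\sum h_lP_l(g)=0$ form a proper subspace. Choose polynomials $Q_l$, not all zero and independent of $n$, with $\sum Q_lP_l=0$ on this subspace. Then $P_0\sum Q_l\Psi_l=O(w^{mn+n})$. Hence $\sum Q_l\Psi_l=O(w^n)$ for all large $n$, and this function vanishes.
\qed

\subsection{Proof of Lemma \ref{algebra}(b)}

The derivation $\partial=z\,d/dz$ of $K(z)$ over $K$ commutes with $D$. Both extend uniquely to the algebraic closure, where they still commute and where the constants of $D$ are still $\CC$. Thus
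\[
D(\partial E/E-i\,\partial v)=\partial(DE/E-iDv)=0,
\]
and $\partial E/E-i\,\partial v=\rho\in\CC$.

On the algebraic curve over $\overline K$ with function field $\overline K(z,v,E)$, this reads $dE/E-\rho\,dz/z=i\,dv$. The left side has at most simple poles. So $v$ has no poles, that is, $v\in\overline K$. The residue at a zero of $z$ shows that $\rho\in\QQ$, and then $E/z^\rho\in\overline K$.
\qed

\end{document}
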